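\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{note}[theorem]{Note}

\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\C}{\mathcal{C}}
\renewcommand{\H}{\mathbf{H}}
\renewcommand{\S}{\mathbf{S}}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\tilde}{\widetilde}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Umbilic hypersurfaces and the Chern-Lashof theorems]
{Umbilic hypersurfaces and the Chern-Lashof theorems\\ in Cartan-Hadamard manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every closed embedded hypersurface of $\R^n$ is totally umbilic, but not convex, in some complete metric with sectional curvature arbitrarily close to $-1$. So a semidefinite second fundamental form does not imply convexity in Cartan-Hadamard manifolds, and places no restriction on topology. This settles a question which goes back to S.\ Alexander in 1977. The proof folds the hypersurface into horospherical sheets joined by slowly turning bends. We also show that every closed manifold embeds in a Cartan-Hadamard manifold with total absolute curvature less than $2+\epsilon$. Thus the Chern-Lashof sphere theorem fails in these spaces as well.
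\end{abstract}

\maketitle

\section{Introduction}
Let $M^n$, $n\geq 3$, be a Cartan-Hadamard manifold, that is, $M$ is complete, simply connected, and has sectional curvature $K\leq 0$. A hypersurface $\Gamma\subset M$ is \emph{infinitesimally convex} if its second fundamental form is semidefinite at each point. For $n=3$ this means that its Gauss-Kronecker curvature $GK$ is nonnegative. Extending a theorem of Hadamard, Chern-Lashof \cite{CL2} and Sacksteder \cite{Sa} proved that closed infinitesimally convex hypersurfaces of Euclidean space $\R^n$ are \emph{convex}, i.e., bound convex bodies. Do Carmo and Warner \cite{dCW} obtained the same result in hyperbolic space $\H^n$. Whether it holds in every Cartan-Hadamard manifold is a question which goes back to Alexander \cite[Rem.\ 4]{Al}, and has remained open even for surfaces \cite[Note 5.2]{Gh}. We show that the answer is negative, in all dimensions and for all topological types:

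\begin{theorem}\label{thm:main}
Let $\Gamma\subset\R^n$, $n\geq 3$, be a closed embedded hypersurface, and $\epsilon>0$. There exists a complete Riemannian metric on $\R^n$, with
$$
-1-\epsilon\leq K\leq -1+\epsilon
$$
everywhere and $K=-1$ outside a compact set, in which $\Gamma$ is totally umbilic but not convex.
\end{theorem}

All manifolds and metrics here are $\C^\infty$, and a \emph{closed} manifold is compact, connected, and has no boundary. \emph{Totally umbilic} means that the principal curvatures coincide at each point, so such hypersurfaces are infinitesimally convex. In particular, almost hyperbolic $3$-spaces contain closed surfaces with $GK\geq 0$ of any genus, knotted in any prescribed way. The known positive results need further hypotheses. Alexander \cite{Al} established convexity when the second fundamental form is \emph{positive} semidefinite with respect to a continuous normal field. Ghomi \cite{Gh} allowed the sign to vary, provided that $K$ vanishes on the tangent planes of $\Gamma$. Theorem \ref{thm:main} shows that no pinching condition can replace these hypotheses.

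Our second result concerns the \emph{total absolute curvature} of a submanifold $N\subset M^n$,
$$
\tau(N):=\frac{1}{|\S^{n-1}|}\int|\det A_\nu|,
$$
where the integral is over the unit normal bundle and $A_\nu$ is the shape operator. For surfaces in $M^3$ we have $2\pi\tau=\int|GK|$. Chern and Lashof \cite{CL1,CL2} showed that closed submanifolds of $\R^n$ satisfy $\tau\geq 2$, that $\tau$ is at least the sum of the Betti numbers, and that $\tau<3$ only for topological spheres. The problem of extending this theory to Cartan-Hadamard manifolds originates with Willmore and Saleemi \cite{WS}. For recent progress on the first statement see Ghomi-Hoisington-Raffaelli-Stavroulakis \cite{GHRS} and Ghomi-Stavroulakis \cite{GS}. The second was disproved in $\H^3$ by Langevin and Solanes \cite{LS,So}. We show that the third fails too, even if $3$ is lowered to any constant greater than $2$:

\begin{theorem}\label{thm:sphere}
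Let $\epsilon>0$. Every closed manifold of dimension $m\geq 2$ embeds in $\H^2\times\R^{2m-1}$ with $\tau<2+\epsilon$. Every closed orientable surface embeds in $\H^2\times\R$ with
$$
\int|GK|<4\pi+\epsilon.
$$
\end{theorem}

The constant $4\pi$ is optimal. Indeed, by \cite{GHRS}, $\int|GK|>4\pi$ for all closed surfaces of positive genus in Cartan-Hadamard $3$-manifolds.

The proof of Theorem \ref{thm:main} takes place in the upper half-space model of $\H^n$, where horizontal hyperplanes are totally umbilic. First we join two of these hyperplanes by a bend, which turns so slowly that a small change of the metric makes it umbilic (Proposition \ref{prop:bend}). Next we fold $\Gamma$ by an isotopy into a stack of sheets (Proposition \ref{prop:fold}). Finally we make the sheets horizontal and very wide, and insert a copy of the bend along each crease (Section \ref{sec:main}). For Theorem \ref{thm:sphere} we stretch a submanifold along a Euclidean factor. Then its curvature concentrates at the critical points of the height function. We show that a saddle contributes almost nothing once it is spread over a nearly ideal square in $\H^2$ (Proposition \ref{prop:saddle}).

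\section{Umbilic Bends}
We write $\H^2$ for the half-plane $\{(s,y)\mid y>0\}$ with the metric $(ds^2+dy^2)/y^2$. The local model for our construction is as follows.

\begin{proposition}\label{prop:bend}
For every $\epsilon>0$ there exist an embedded curve $\gamma\subset\H^2$, a number $0<b<1/9$, and a smooth function $\varphi$ with compact support in $\{b/2<y<2\}$, with the following properties.
\begin{enumerate}[(i)]
\item $\gamma$ consists of two horizontal rays, at heights $1$ and $b$, which extend to $s=-\infty$, and an arc between them, in the interior of which $y$ has nonvanishing derivative. The function $s$ has exactly one critical point on $\gamma$. This is a nondegenerate maximum in the interior of the arc, where $s=0$.
\item For every Riemannian manifold $(\Sigma,k)$, the hypersurface $\gamma\times\Sigma$ is totally umbilic in $\H^2\times\Sigma$ with respect to the metric
\begin{equation}\label{eq:model}
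\frac{ds^2+dy^2+e^{2\varphi}k}{y^2}.
\end{equation}
\item If $k$ is flat, then the curvature of \eqref{eq:model} satisfies $|K+1|\leq\epsilon/2$.
\end{enumerate}
\end{proposition}

Fix a smooth function $\Theta\colon\R\to[0,\pi]$ with $\Theta=0$ on $(-\infty,0]$, $\Theta=\pi$ on $[1,\infty)$, and $\Theta'>0$ on $(0,1)$. For $\delta>0$ set $\theta(u):=\Theta(\delta u)$. We assume that $\delta$ is so small that $\theta'\leq 1$. Let $\gamma(u)=(s(u),y(u))$ solve
$$
s'=y\cos\theta,\qquad y'=-y\sin\theta,
$$
with $y(0)=1$, and $s=0$ at the point $u_*$ where $\theta=\pi/2$. Then $\gamma$ has unit speed. It satisfies (i), since $s''(u_*)=-y\theta'(u_*)<0$, with
$$
b=\exp\left(-\frac1\delta\int_0^1\sin\Theta\right).
$$
So $b<1/9$ for small $\delta$. The vector field $\nu:=y(\sin\theta,\cos\theta)$ is a unit normal of $\gamma$, and the corresponding geodesic curvature is
\begin{equation}\label{eq:kappa}
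\kappa:=\langle\nabla_{\gamma'}\gamma',\nu\rangle=\cos\theta-\theta'.
\end{equation}
In particular $|\kappa|\leq 2$. We need a tubular neighborhood of $\gamma$ whose width does not depend on $\delta$.

\begin{lemma}\label{lem:tube}
The map $E(u,r):=\exp_{\gamma(u)}(r\nu(u))$ is an embedding on $\R\times(-1/10,1/10)$.
\end{lemma}
\begin{proof}
The pullback of the metric by $E$ is
\begin{equation}\label{eq:fermi}
dr^2+(\cosh r-\kappa(u)\sinh r)^2du^2.
\end{equation}
So $E$ is a local diffeomorphism on this strip, and we only need to check that it is one-to-one. Suppose that $E(u_1,r_1)=E(u_2,r_2)=:p$ with $u_1<u_2$. Then $\dist(\gamma(u_1),\gamma(u_2))\leq 1/5$. We claim that $u_2-u_1\leq 2/5$.

First suppose that $u_*\in[u_1,u_2]$. Since $\sin\theta\geq 1/2$ on $[u_*-1,u_*+1]$, and $\log y$ is $1$-Lipschitz on $\H^2$,
$$
\frac12\min\{1,u_2-u_1\}\leq\int_{u_1}^{u_2}\sin\theta\,du=\log\frac{y(u_1)}{y(u_2)}\leq\frac15,
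$$
which yields the claim. If $u_*\notin[u_1,u_2]$, then both $s$ and $y$ are monotone on $[u_1,u_2]$. So the Euclidean length of this part of $\gamma$ is at most $\sqrt2$ times the Euclidean distance between its endpoints. That distance is at most $y(u_2)(e^{1/5}-1)$. Since $y\geq y(u_2)$ on $[u_1,u_2]$, we obtain $u_2-u_1\leq\sqrt2\,(e^{1/5}-1)<2/5$.

It follows that $d(u):=\dist(p,\gamma(u))\leq 1/2$ on $[u_1,u_2]$. The Hessian of $\cosh\dist(p,\cdot)$ is this function times the metric. Hence
$$
(\cosh d)''\geq\cosh d-2\sinh d>0
$$
on $[u_1,u_2]$. But $u_1$ and $u_2$ are both critical points of $\cosh d$, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:bend}]
Fix a smooth function $\chi$ with compact support in $(-1/10,1/10)$ and $\chi=1$ near $0$. By Lemma \ref{lem:tube} we may set
$$
\varphi\big(E(u,r)\big):=\theta'(u)\,r\chi(r),
$$
and extend $\varphi$ by zero to $\H^2$. Its support is compact and lies within distance $1/10$ of $\gamma$, hence in $\{b/2<y<2\}$. Furthermore $d\varphi(\nu)=\theta'$ along $\gamma$. The coefficients of \eqref{eq:fermi}, their reciprocals, and their first derivatives are bounded independently of $\delta$. Since the derivatives $\theta'$, $\theta''$, $\theta'''$ are $O(\delta)$,
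\begin{equation}\label{eq:small}
|\nabla\varphi|+|\nabla^2\varphi|=O(\delta).
\end{equation}

The metric \eqref{eq:model} is a warped product over $\H^2$ with warping function $w:=e^\varphi/y$, and we use the standard formulas for such metrics \cite{BO}. The principal curvature of $\gamma\times\Sigma$ in the direction of $\gamma$ is $\kappa$. All directions tangent to $\Sigma$ are principal as well, with curvature
$$
-d(\log w)(\nu)=d(\log y)(\nu)-d\varphi(\nu)=\cos\theta-\theta'.
$$
By \eqref{eq:kappa} this equals $\kappa$, which proves (ii).

If $k$ is flat, then each eigenvalue of the curvature operator of \eqref{eq:model} is $-1$, an eigenvalue of $-\nabla^2w/w$, or $-|\nabla w|^2/w^2$. For $w=1/y$ all these numbers equal $-1$. So for $w=e^\varphi/y$ they are $-1+O(\delta)$, by \eqref{eq:small}. Choosing $\delta$ small yields (iii).
\end{proof}

\section{Folding of Hypersurfaces}
Here we write points of $\R^n$ as $(x,t)\in\R^{n-1}\times\R$, and call $t$ the \emph{height}. A \emph{pattern} is a sequence $\Omega_j\subset\R^{n-1}$, $j\in\Z$, of compact smooth domains, possibly disconnected and all but finitely many empty, such that
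$$
\Omega_{j-1}\cup\Omega_{j+1}\subset\operatorname{int}\Omega_j\qquad\text{for odd } j.
$$
Set $\Sigma_j:=\partial\Omega_j$, and let $Q_j$ be the closure of the symmetric difference of $\Omega_j$ and $\Omega_{j+1}$. Then $\partial Q_j$ is the disjoint union of $\Sigma_j$ and $\Sigma_{j+1}$. Near $\Sigma_j$ the regions $Q_{j-1}$ and $Q_j$ lie on the same side of $\Sigma_j$, namely the inside for odd $j$ and the outside for even $j$. We use coordinates $(z,s)$ near $\Sigma_j$, where $z$ is the nearest point of $\Sigma_j$, and $s$ is the signed distance from $\Sigma_j$ which is negative on that side.

We say that a closed embedded hypersurface $\Gamma\subset\R^n$ is \emph{folded} along this pattern if there is an increasing sequence of heights $t_j$, unbounded in both directions, such that:
\begin{enumerate}[(a)]
\item the projection $(x,t)\mapsto x$ maps the \emph{sheet} $\Gamma\cap\{t_j<t<t_{j+1}\}$ diffeomorphically onto $\operatorname{int}Q_j$;
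\item the \emph{crease} $\Gamma\cap\{t=t_j\}$ equals $\Sigma_j\times\{t_j\}$, and near it $\Gamma$ is given by $s=-(t-t_j)^2q(z,t)$ for a smooth positive function $q$.
\end{enumerate}

\begin{proposition}\label{prop:fold}
Every closed embedded hypersurface $\Gamma\subset\R^n$ is isotopic to a folded one. Any two hypersurfaces which are folded along the same pattern are isotopic.
\end{proposition}

The first claim is proved by an elementary corrugation, in the spirit of the wrinkling of Eliashberg and Mishachev \cite{EM}. The only delicate point is that no topology should be created near the critical points of the height.

\subsection{Existence}
After a small isotopy, $t$ is a Morse function on $\Gamma$ whose critical points $p_i$ have distinct heights $h_i$. Let $F\colon\R^n\to\R$ be a smooth function, equal to $1$ outside a compact set, such that $0$ is a regular value and $\Gamma=F^{-1}(0)$. Set
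$$
Z:=\{\nabla_xF=0\}.
$$
Then $Z\cap\Gamma$ consists of the points $p_i$. At $p_i$ the Hessian of $F$ in $x$ is nondegenerate, and $\partial_tF$ has a sign $e_i=\pm1$. So near $p_i$ the set $Z$ is an arc, parametrized by $t$ in an open interval $I_i\ni h_i$, on which $F$ has the sign of $e_i(t-h_i)$. We may assume that the closures of the intervals $I_i$ are disjoint. By compactness there is $0<\eta<1/2$ such that $Z\cap\{|F|\leq\eta\}$ lies in the union of these arcs.

Fix $A>2\max|\partial_tF|$. Take a fine, locally finite subdivision of $\R$ which includes the points $h_i$. Over each interval of the subdivision erect a tent with slopes $\pm A$, which vanishes at the endpoints and points either up or down. If the interval meets $I_i$, we give the tent the sign of $e_i(t-h_i)$. If the subdivision is fine enough, this defines a piecewise linear function $\psi_0$ with
$$
|\psi_0|\leq\eta,\qquad\text{and}\qquad e_i(t-h_i)\psi_0(t)\geq0\quad\text{on } I_i.
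$$
Let $t_j$ be the corners of $\psi_0$, numbered in increasing order so that the local minima have odd index. Note that $h_i$ is not a corner, and $\psi_0'(h_i)=e_iA$.

\begin{lemma}\label{lem:Z}
For $0\leq\sigma\leq1$, the only zeros of $F(x,t)+\sigma\psi_0(t)$ on $Z$ are the points $p_i$.
\end{lemma}
\begin{proof}
At such a zero $|F|\leq\eta$, so it lies on one of the arcs above. There $F$ and $\psi_0$ do not have opposite signs. Hence $F=0$.
\end{proof}

Next we round off the corners. Let $\rho>0$ be small. Choose a smooth function $\beta$ with $0\leq\beta'\leq2$, such that $\beta(t)=t_j$ for $|t-t_j|\leq\rho$, and $\beta(t)=t$ at distance at least $3\rho$ from the corners. Choose a smooth function $\psi$ with $|\psi-\psi_0|\leq A\rho$, which equals $\psi_0$ at distance at least $\rho$ from the corners, and whose critical points are nondegenerate and are precisely the $t_j$. Set
$$
\tilde F(x,t):=F\big(x,\beta(t)\big)+\psi(t),\qquad F_\sigma:=(1-\sigma)F+\sigma\tilde F.
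$$

We claim that, for small $\rho$, zero is a regular value of $F_\sigma$ for all $0\leq\sigma\leq 1$. At distance at least $3\rho$ from the corners, $F_\sigma=F+\sigma\psi_0$. So there, by Lemma \ref{lem:Z}, we only need to check the points $p_i$, where $\partial_tF_\sigma=\partial_tF+\sigma e_iA\neq0$. If $|t-t_j|\leq3\rho$, then $F_\sigma(\cdot,t)$ is within $O(\rho)$ of $F(\cdot,t_j)+\sigma\psi_0(t_j)$ in the $\C^1$ norm. Zero is a regular value of the latter function by Lemma \ref{lem:Z}, since $t_j\neq h_i$. As all the zero sets lie in a fixed compact set, the claim follows. Thus $\Gamma$ is isotopic to $\tilde\Gamma:=\tilde F^{-1}(0)$.

We have also shown that zero is a regular value of $f_j:=\tilde F(\cdot,t_j)$. Set $\Omega_j:=\{f_j\leq0\}$. By the choice of $A$ and $\beta$, the derivative $\partial_t\tilde F$ has the same sign as $\psi'$ everywhere. So $f_j<f_{j\pm1}$ for odd $j$, which shows that the $\Omega_j$ form a pattern. It also follows that $\tilde F(x,\cdot)$ has a zero in $(t_j,t_{j+1})$ precisely when $x\in\operatorname{int}Q_j$, and this zero is unique and simple. This yields (a). Finally, for $|t-t_j|\leq\rho$, the equation of $\tilde\Gamma$ is
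$$
f_j(x)=\psi(t_j)-\psi(t).
$$
This yields (b), because $df_j\neq0$ on $\Sigma_j$ and $\psi''(t_j)\neq0$. So $\tilde\Gamma$ is folded.

\subsection{Uniqueness}
Let $\Gamma$ and $\Gamma'$ be folded along the same pattern. There is a unique bijection $\iota\colon\Gamma\to\Gamma'$ which commutes with the projection to $\R^{n-1}$ and matches the sheets and creases of the same index. By (a), it is a diffeomorphism on each sheet. By (b), the functions $z$ and $v:=(t-t_j)\sqrt q$ are smooth coordinates near a crease. In these coordinates the projection is given by $s=-v^2$, and $v>0$ on the upper sheet. So $\iota$ is the identity in the coordinates $(z,v)$, and hence is a diffeomorphism.

Now move each point $p\in\Gamma$ to $\iota(p)$ with constant speed along the vertical line through $p$. The points of $\Gamma$ on a vertical line remain distinct, since $\iota$ preserves their order. The maps remain immersions on the sheets by (a), and along the creases because $\partial t/\partial v$ remains positive. So we obtain an isotopy, which completes the proof of Proposition \ref{prop:fold}.

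\section{Proof of Theorem \ref{thm:main}}\label{sec:main}
We identify $\R^n$ with the upper half-space by setting $y=e^t$, and start with the hyperbolic metric
$$
g_0:=\frac{|dx|^2+dy^2}{y^2}.
$$
By the isotopy extension theorem \cite[Ch.\ 8]{Hi}, it suffices to prove the theorem for some hypersurface isotopic to $\Gamma$. By Proposition \ref{prop:fold}, we may assume that $\Gamma$ is folded along a pattern $\Omega_j$. Dilating the variable $x$, and using that proposition again, we see that any hypersurface folded along the pattern $L\Omega_j$, for any $L\geq 1$, is isotopic to $\Gamma$.

\subsection{The hypersurface}
Let $\gamma$, $b$, $\varphi$ be given by Proposition \ref{prop:bend}, and set $a_j:=b^{-j}$. Let $\gamma_j$ and $\varphi_j$ be the images of $\gamma$ and $\varphi$ under the dilation $(s,y)\mapsto a_j(s,y)$. Then the rays of $\gamma_j$ have heights $a_j$ and $a_{j-1}$. This dilation is an isometry of $\H^2$, and changes the warping function only by a constant factor. So $\gamma_j$ and $\varphi_j$ still have properties (ii) and (iii). Choose $R$ so that the nonhorizontal part of $\gamma_j$ and the support of $\varphi_j$ lie in a compact subset of $\{|s|<R\}$, for each of the finitely many $j$ with $\Omega_j\neq\emptyset$.

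Let $L$ be so large that the coordinates $(z,s)$ about $L\Sigma_j$ are defined for $|s|\leq3R$, and these collars of $L\Sigma_j$ and $L\Sigma_{j+1}$ are disjoint for each $j$. Set
\begin{align*}
W_j&:=\big\{(z,s,y)\mid z\in L\Sigma_j,\ (s,y)\in\gamma_j,\ s\geq-R\big\},\\
P_j&:=\big\{(x,a_j)\mid x\in LQ_j,\ \dist(x,\partial (LQ_j))\geq R\big\},
\end{align*}
where the distance is Euclidean. The bend $W_j$ lies between the heights $a_{j-1}$ and $a_j$, is horizontal near its boundary, and connects $P_{j-1}$ to $P_j$. So the union $\Gamma_L$ of all these sets is a smooth embedded hypersurface. By property (i), it is folded along $L\Omega_j$, with creases where $s=0$ on $W_j$. Hence $\Gamma_L$ is isotopic to $\Gamma$.

\subsection{The metric}
We change $g_0$ only in the compact sets
$$
B_j:=\big\{(z,s,y)\mid z\in L\Sigma_j,\ |s|\leq2R,\ a_{j-1}/3\leq y\leq3a_j\big\}.
$$
These sets are pairwise disjoint. Indeed, $B_j$ and $B_{j+1}$ lie over disjoint collars, while for $i\geq j+2$ the heights of $B_j$ and $B_i$ do not overlap, because $b<1/9$. For the same reasons, $\Gamma_L$ coincides with $\gamma_j\times L\Sigma_j$ in $B_j$.

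Near $\Sigma_j$ the Euclidean metric has the form $ds^2+k_s$, for a smooth family of metrics $k_s$ on $\Sigma_j$. So, identifying $L\Sigma_j$ with $\Sigma_j$, in $B_j$ we have
$$
g_0=\frac{ds^2+dy^2+L^2k_{s/L}}{y^2}.
$$
Let $\chi(s)$ and $\zeta_j(y)$ be smooth functions with values in $[0,1]$, independent of $L$. We require that $\chi=1$ on $[-R,R]$ and $\zeta_j=1$ on $[a_{j-1}/2,2a_j]$, and that their supports lie in $(-2R,2R)$ and $(a_{j-1}/3,3a_j)$ respectively. In $B_j$ set
\begin{equation}\label{eq:g}
g:=\frac{ds^2+dy^2+e^{2\varphi_j}L^2k_{\sigma/L}}{y^2},\qquad\text{where}\quad\sigma:=\big(1-\chi(s)\zeta_j(y)\big)s.
\end{equation}
Then $g=g_0$ near $\partial B_j$. So setting $g:=g_0$ outside the sets $B_j$ yields a smooth metric. It is complete, since it agrees with $g_0$ outside a compact set.

\subsection{Umbilicity}
Let $p\in\Gamma_L$. Suppose first that $p\in B_j$ and $|s(p)|<R$. Since $a_{j-1}\leq y(p)\leq a_j$, we have $\sigma=0$ near $p$. So near $p$ the metric $g$ has the form \eqref{eq:model}, with $\varphi_j$ in place of $\varphi$ and $k=L^2k_0$. Thus $p$ is an umbilic point by property (ii).

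In all other cases $\Gamma_L$ is horizontal near $p$. Furthermore, near $p$ either $g=g_0$, or else $g$ is given by \eqref{eq:g} with $\varphi_j=0$ and $\zeta_j=1$. In both situations
$$
g=\frac{h+dy^2}{y^2},
$$
for a metric $h$ in the variable $x$ which does not depend on $y$. In such a metric all principal curvatures of the level sets of $y$ equal $1$, with respect to the upward normal. So again $p$ is umbilic.

Along a bend, a continuous unit normal of $\Gamma_L$ turns from upward to downward. Hence the principal curvature of $\Gamma_L$ with respect to this normal takes both values $1$ and $-1$. So $\Gamma_L$ is not convex.

\subsection{Curvature}
It remains to estimate the curvature of $g$ in $B_j$. Here we use the fact that a very large fiber of a warped product is almost flat, as in the constructions of Farrell and Jones \cite{FJ}. Given $z_0\in\Sigma_j$, take normal coordinates for $k_0$ at $z_0$, and multiply them by $L$. The function $\sigma$ does not depend on $L$. So, as $L\to\infty$, the coefficients of $L^2k_{\sigma/L}$ converge in the $\C^2$ norm to those of the Euclidean metric, as functions of $(s,y)$ and of the new coordinates in the unit ball. The convergence is uniform in $z_0$, and $(s,y)$ ranges over a fixed compact rectangle. Thus the curvature tensor of $g$ in $B_j$ converges uniformly to that of \eqref{eq:model} with flat fiber. By property (iii), $|K+1|\leq\epsilon$ for large $L$, which completes the proof.

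\begin{note}
With respect to $g_0$ itself, the principal curvatures of $\Gamma_L$ on a bend are $\cos\theta-\theta'$ and $\cos\theta+O(1/L)$. Thus every isotopy class of closed hypersurfaces in $\H^n$ contains members whose traceless second fundamental form is uniformly as small as we wish. By \cite{dCW}, the change of metric cannot be dispensed with in Theorem \ref{thm:main}.
\end{note}

\section{Saddles with Small Total Curvature}
Now let $2\leq m<n$, and $M:=X\times\R$, where $X:=\H^2\times\R^{n-3}$. We denote the last coordinate of $M$ by $t$, and let $S_\lambda\colon M\to M$ be the map which multiplies $t$ by $\lambda$. In this section $\H^2$ is the Klein disk, with coordinates $x=(x_1,x_2)$. Its inverse metric and Christoffel symbols are
\begin{equation}\label{eq:klein}
g^{ij}=(1-|x|^2)(\delta_{ij}-x_ix_j),\qquad \Gamma^k_{ij}=\phi_i\delta_{jk}+\phi_j\delta_{ik},\qquad \phi_i:=\frac{x_i}{1-|x|^2}.
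\end{equation}

For $0<c<1/\sqrt2$, the set $[-c,c]^2$ is a geodesic square in $\H^2$. Its angle $\alpha$ satisfies
$$
\cos\alpha=\frac{c^2}{1-c^2}.
$$
So $\alpha\to0$ as $c\to1/\sqrt2$. Fix a smooth even function $f\colon\R\to\R$ with $f=0$ on $[-c,c]$ and $f'>0$ on $(c,\infty)$, such that $f(s)=e^{-1/(s-c)}$ for $s$ slightly larger than $c$, and $f(s)=s^2$ for $s\geq1$. Consider the following functions of $(x,z)\in\H^2\times\R^{m-2}\subset X$:
$$
\pm\big(|x|^2+|z|^2\big),\qquad\qquad f(x_1)-f(x_2)+\sum_i\pm z_i^2.
$$
We call the graph in $M$ of a positive multiple of the first function a \emph{model extremum}, and that of the second a \emph{model saddle}. The critical set of $t$ is a point in the first case, and the square $[-c,c]^2\times\{0\}$ in the second.

\begin{proposition}\label{prop:saddle}
Let $P$ be a sufficiently small neighborhood of the critical set of $t$ in one of these models. Then
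$$
\limsup_{\lambda\to\infty}\tau(S_\lambda P)\leq
\begin{cases}
1 & \text{for a model extremum},\\
2\alpha/\pi & \text{for a model saddle}.
\end{cases}
$$
\end{proposition}

The idea of trading extrinsic curvature for the area of hyperbolic polygons also underlies the examples of Langevin and Solanes \cite{LS,So}.

\begin{proof}
As in Euclidean space, $\tau$ may be computed in any totally geodesic submanifold which contains $S_\lambda P$. We use $\H^2\times\R^{m-2}\times\R$. After rescaling $\lambda$, and possibly reflecting $t$, the set $S_\lambda P$ lies in the graph of $\lambda(u(x)+q(z))$, where $q$ is a nondegenerate quadratic form and
$$
u=f(x_1)\pm f(x_2).
$$
Here the minus sign corresponds to a saddle. For an extremum we take the plus sign, and interpret $c$ as $0$ and $f(s)$ as $s^2$. We may assume that $x$ ranges over $U:=(-c',c')^2$, where $c'>c$ is as close to $c$ as we like. Then
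$$
\tau(S_\lambda P)\leq\frac{2}{|\S^m|}\int_{U\times\R^{m-2}}\frac{\lambda^m\,|\det\nabla^2u|\,|\det\nabla^2q|}{\big(1+\lambda^2|\nabla u|^2+\lambda^2|\nabla q|^2\big)^{(m+1)/2}}.
$$
Substitute $\xi=\lambda\nabla q$ and integrate in $\xi$. Since $\int_{\R^k}(1+|\xi|^2)^{-(k+1)/2}d\xi=|\S^k|/2$ for $k=2$ and $k=m$, we obtain
\begin{equation}\label{eq:2d}
\tau(S_\lambda P)\leq\frac1{2\pi}\int_U\frac{\lambda^2\,|\det(u_{;ij})|}{\big(1+\lambda^2|\nabla u|^2\big)^{3/2}}\,\frac{dx}{\sqrt{\det(g_{ij})}},
\end{equation}
where $u_{;ij}=\partial_{ij}u-\phi_i\partial_ju-\phi_j\partial_iu$ by \eqref{eq:klein}.

We have $f''>0$ and $f'/f''\to0$ as $s\to c^+$. So for $c'$ close to $c$, we have $0\leq2\phi_if'(x_i)\leq f''(x_i)$ on $U$. Thus $|u_{;ii}|\leq f''(x_i)$. Furthermore $|u_{;12}|\leq C|\nabla u|$ for a constant $C$, since $\partial_{12}u=0$. Hence
$$
|\det(u_{;ij})|\leq f''(x_1)f''(x_2)+C^2|\nabla u|^2.
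$$
The contribution of the last term to \eqref{eq:2d} tends to zero. Indeed, the function $\lambda^2|\nabla u|^2(1+\lambda^2|\nabla u|^2)^{-3/2}$ is bounded by $1$ and converges to zero at every point.

The term $f''(x_1)f''(x_2)$ vanishes outside the four corner regions where $|x_1|,|x_2|>c$. On each of these regions, $x\mapsto\omega:=\lambda\,du(x)$ is a diffeomorphism onto a rectangle in a coordinate quadrant $\mathcal Q$. As $\lambda\to\infty$ these rectangles exhaust $\mathcal Q$, and for fixed $\omega$ the point $x$ converges to the corresponding vertex $v=(\pm c,\pm c)$. So, by dominated convergence, the contribution of this region to \eqref{eq:2d} tends to
$$
\frac1{2\pi}\int_{\mathcal Q}\frac{1}{(1+|\omega|_v^2)^{3/2}}\,\frac{d\omega}{\sqrt{\det(g_{ij}(v))}}=\frac{\measuredangle_v\mathcal Q}{2\pi}.
$$
Here the norm and the angle are those of the cotangent plane at $v$, and we have used polar coordinates in that plane. For an extremum $v=0$, and the four angles equal $\pi/2$. For a saddle, the quadrant at $v=(c,c)$ is spanned by $dx_1$ and $-dx_2$. By \eqref{eq:klein}, the cosine of its angle is $-g^{12}/g^{11}=c^2/(1-c^2)$. So this angle is $\alpha$. By symmetry the same holds at the other vertices, which completes the proof.
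\end{proof}

Away from the critical points, stretching removes all curvature:

\begin{lemma}\label{lem:regular}
Let $P$ be a compact subset of an $m$-dimensional submanifold $N\subset M$ which contains no critical point of $t|_N$. Then $\tau(S_\lambda P)\to0$ as $\lambda\to\infty$.
\end{lemma}
\begin{proof}
We may cover $P$ by finitely many compact patches of the form $(v,t)\mapsto(p(v,t),t)$, where each $p(\cdot,t)$ is an immersion into $X$. The image of such a patch under $S_\lambda$ is parametrized by $(v,t)\mapsto(p(v,t/\lambda),t)$. In these coordinates the induced metric is bounded above and below, uniformly for large $\lambda$. Since $M$ is a product, the components of the second fundamental form of type $vv$, $vt$, and $tt$ are $O(1)$, $O(\lambda^{-1})$, and $O(\lambda^{-2})$ respectively. So $\det A_\nu=O(\lambda^{-2})$ for all unit normals $\nu$, while the volume of the patch is $O(\lambda)$.
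\end{proof}

\section{Proof of Theorem \ref{thm:sphere}}
Every closed $m$-manifold admits a Morse function with exactly two local extrema \cite{Mo}. The graph of this function over a Whitney embedding in $\R^{2m}$ is a submanifold of $\R^{2m+1}$, on which it becomes the height. Closed orientable surfaces have standard embeddings in $\R^3$ with such a height function. So Theorem \ref{thm:sphere} follows from:

\begin{proposition}\label{prop:extrema}
Let $N^m\subset\R^n$, $2\leq m<n$, be a closed embedded submanifold. Suppose that the height $t$ is a Morse function on $N$ with exactly $e$ local extrema. Then for every $\epsilon>0$ there is a diffeomorphism $\Phi\colon\R^n\to\H^2\times\R^{n-2}$ such that $\tau(\Phi(N))<e+\epsilon$.
\end{proposition}

\subsection{Flattening the saddles}
We call the critical points of $t|_N$ other than the local extrema \emph{saddles}, and let $\ell$ be their number. Choose $c$ so that $2\ell\alpha/\pi<\epsilon$. After a generic shear $(p,t)\mapsto(p+tv,t)$, the critical points have distinct projections to $\R^{n-1}$. Near a critical point, of height $t_0$, the projection embeds $N$ in $\R^{n-1}$. So by the Morse lemma there are local coordinates $w_i$ on $\R^{n-1}$ in which a neighborhood of this point in $N$ is given by
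$$
w_{m+1}=\dots=w_{n-1}=0,\qquad t=t_0+\sum_{i\leq m}\pm w_i^2.
$$
At a saddle we may assume that the sum begins with $w_1^2-w_2^2$.

For $\rho>0$ set $d_\rho(s):=\rho^2f(s/\rho)-s^2$. This function vanishes for $|s|\geq\rho$, and its $\C^1$ norm is $O(\rho)$. Near each saddle, add to the height of $N$ the function
$$
\chi(w)\big(d_\rho(w_1)-d_\rho(w_2)\big),
$$
where $\chi$ is a fixed cutoff function which equals $1$ near $0$. For small $\rho$ this perturbation is $\C^1$-small. So it is realized by an ambient isotopy, and creates no critical points outside a neighborhood of $0$ on which $\chi=1$. In that neighborhood, and in the coordinates $(x_1,x_2,z_1,\dots,z_{n-3}):=w/\rho$, the new height is
$$
t_0+\rho^2\Big(f(x_1)-f(x_2)+\sum_{i\leq m-2}\pm z_i^2\Big).
$$
Its critical set is the square $[-c,c]^2\times\{0\}$. Let $N'$ be the resulting submanifold. We use the coordinates $w/\rho$ near the local extrema as well.

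\subsection{Stretching}
Fix $r$ with $\sqrt2\,c<r<1$. For small $\rho$, the coordinate balls $|(x,z)|\leq r$ which belong to different critical points are disjoint. Map each of them to the subset of $X$ with the same coordinates, and compose with isometries of $X$ so that the images are disjoint. We may assume that all these maps preserve orientation, since the reflection $x_1\mapsto-x_1$ preserves the models. By the disk theorem \cite[Ch.\ 8]{Hi}, they extend to a diffeomorphism $\Psi\colon\R^{n-1}\to X$.

Let $N''\subset M$ be the image of $N'$ under $(p,t)\mapsto(\Psi(p),t)$. The critical set of $t|_{N''}$ has $e+\ell$ components. Near $e$ of them $N''$ is a model extremum, and near the others it is a model saddle, up to isometries of $X$ and vertical translations. We apply Proposition \ref{prop:saddle} to small open neighborhoods of these components, and Lemma \ref{lem:regular} to the rest of $N''$. This yields
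$$
\limsup_{\lambda\to\infty}\tau(S_\lambda N'')\leq e+\frac{2\ell\alpha}{\pi}<e+\epsilon,
$$
which proves Proposition \ref{prop:extrema}, and hence Theorem \ref{thm:sphere}.

\subsection{Generalizations}
We close with two extensions of Theorem \ref{thm:sphere}.

\subsubsection{Negative curvature}
The flat factor is not essential. For $0<\mu\leq1$, the metric
$$
dr^2+e^{2r}dx^2+e^{2\mu r}|dz|^2
$$
on $\R\times\R\times\R^{n-2}$ is homogeneous and has curvature $-1\leq K\leq-\mu^2$. As $\mu\to0$, it converges smoothly on compact sets to the metric of $\H^2\times\R^{n-2}$. So each submanifold in Theorem \ref{thm:sphere} satisfies the same inequality in these metrics, once $\mu$ is small.

\subsubsection{Knotted surfaces}
Proposition \ref{prop:extrema} preserves the knot type. For instance, a thin tube about a trefoil knot in $2$-bridge position has a Morse height function with four local extrema. So $\H^2\times\R$ contains knotted tori with $\int|GK|<8\pi+\epsilon$. In $\R^3$, by contrast, knotted tori satisfy $\int|GK|\geq16\pi$, by a theorem of Langevin and Rosenberg \cite{LR}.

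\end{document}
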